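\documentclass{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\eps}{\varepsilon}

\title[Endpoint Restriction-Brascamp--Lieb Inequalities]{Endpoint Restriction-Brascamp--Lieb Inequalities for Analytic Submanifolds of $\mathbb{R}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the restriction-Brascamp--Lieb conjecture for real-analytic submanifolds of $\R^n$: the global inequality holds, without loss, for every datum with finite Brascamp--Lieb constant. The same is true for smooth submanifolds under a generic finite type hypothesis. Applications to multilinear restriction and convolution inequalities are given.
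\end{abstract}

\section{Introduction}
This article concerns inequalities of the form
\begin{equation}\label{rbl}
\int_{\R^n}\prod_{j=1}^m|E_jg_j|^{2p_j}\lesssim\prod_{j=1}^m\|g_j\|_{L^2(U_j)}^{2p_j},
\end{equation}
in which $p_j>0$ and
$$E_jg(x)=\int_{U_j}e^{-2\pi ix\cdot\Sigma_j(y)}g(y)dy$$
is the \textit{Fourier extension operator} for an $n_j$-dimensional submanifold $S_j$, parametrised by $\Sigma_j$ on a neighbourhood $U_j$ of $0\in\R^{n_j}$. Linearising the $\Sigma_j$ and applying Plancherel's theorem leads to the \textit{Brascamp--Lieb inequality}
$$\int_{\R^n}\prod_{j=1}^m(f_j\circ L_j)^{p_j}\leq \mathrm{BL}(\mathbf L,\mathbf p)\prod_{j=1}^m\Bigl(\int f_j\Bigr)^{p_j},\qquad L_j=(\mathrm d\Sigma_j(0))^*.$$
The \textit{restriction-Brascamp--Lieb conjecture} asserts that if $\mathrm{BL}(\mathbf L,\mathbf p)$ is finite, then \eqref{rbl} holds for smooth $S_j$ once the $U_j$ are small enough; see \cite{BBFL}, \cite{Zhang}, \cite{BB} and \cite[Section 2.1]{BNS}. It contains the endpoint case of the multilinear restriction conjecture of Bennett, Carbery and Tao \cite{BCT}.

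On a ball of radius $R$, inequality \eqref{rbl} is known with a loss of $R^\eps$ \cite{BCT}, \cite{BBFL}, and with a power of $\log R$ \cite{BEsc}, \cite{Zhang}. Tao \cite{Tao} removed the loss in the setting of \cite{BCT} away from the endpoint. Bennett, Nakamura and Shiraki \cite{BNS} obtained \eqref{rbl} itself when every $S_j$ is a curve. Two non-oscillatory analogues are known without loss: the Kakeya form, due to Guth \cite{Guth} and Zhang \cite{Zhang}, and the nonlinear Brascamp--Lieb inequality \cite{BBBCF}.

Here we establish \eqref{rbl} for \textit{every} finite datum, provided the submanifolds are real-analytic, or are smooth and satisfy a generic condition. We do not settle the conjecture for all smooth submanifolds, since our argument leaves out those with a certain degeneracy of infinite order.

Throughout we translate so that $\Sigma_j(0)=0$. We write $V_j=\ker L_j$ for the normal space to $S_j$ at the origin, $k_j=n-n_j$ for its dimension, and $P=\sum_jp_j$.

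\section{Inequalities and applications}
For a subspace $W$ of $\R^n$ let
$$\Delta(W)=(P-1)\dim W-\sum_jp_j\dim(W\cap V_j).$$
By \cite{BCCT}, the constant $\mathrm{BL}(\mathbf L,\mathbf p)$ is finite if and only if
\begin{equation}\label{finite}
\Delta(\R^n)=0\quad\mbox{and}\quad\Delta(W)\geq0\;\mbox{ for all }W.
\end{equation}
A proper nonzero subspace with $\Delta(W)=0$ is called \textit{critical}. Our main result is the following.

\begin{theorem}\label{main}
Suppose that $\Sigma_1,\dots,\Sigma_m$ are real-analytic and that $\mathrm{BL}(\mathbf L,\mathbf p)$ is finite. Then \eqref{rbl} holds for all sufficiently small neighbourhoods $U_j$.
\end{theorem}

To state the smooth version, call $S_j$ \textit{degenerate along} $W$ if some submanifold of $W^\perp$ of dimension $\dim(T_0S_j\cap W^\perp)$ has contact of infinite order with $S_j$ at the origin. This is automatic if $W$ and $V_j$ are in \textit{general position}, meaning that $W\cap V_j=\{0\}$ or $W+V_j=\R^n$. Our finite type hypothesis is
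\begin{equation}\tag{FT}
\begin{gathered}\mbox{if $W$ is critical and every $S_j$ is degenerate along $W$,}\\ \mbox{then $W$ is in general position with every $V_j$.}\end{gathered}
\end{equation}

\begin{theorem}\label{smooth}
Theorem \ref{main} remains true for smooth submanifolds satisfying {\rm(FT)}. For any given tangent spaces, {\rm(FT)} holds on an open dense set of smooth submanifolds.
\end{theorem}

We make a few comments on these statements. Neither theorem restricts the datum, so both reach the whole closed Brascamp--Lieb polytope, including the faces on which critical subspaces appear. If there are no critical subspaces then (FT) is vacuous. When $\sum_jp_jn_j=n$ the finiteness hypothesis is necessary, as one sees by concentrating the $g_j$ at the origin.

The weights behind the proof are tomographic in nature. If $\phi$ is convex and $|\nabla\phi|\leq1$, then $\det(\nabla^2\phi|_V)$ has bounded integral over every translate of a subspace $V$. On the other hand, \eqref{finite} implies that
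$$\prod_j\det(H|_{V_j})^{p_j}\gtrsim(\det H)^{P-1}$$
for positive definite $H$, and optimal transport allows $\det\nabla^2\phi$ to be prescribed. The Stein-type inequality discussed in \cite{BNS} would turn these facts into \eqref{rbl}, but it is false, even with a small power loss \cite{Cairo}, \cite{CZ}, \cite{CFKOZZ}. We show that these particular weights are nonetheless admissible, for as long as the average of $\nabla^2\phi$ over a cube of side $r$ has eccentricity below a small power of $r$. Larger eccentricity either yields a power gain or forces the local spectrum to satisfy further equations. Each new equation gives a new conservation law, and this can happen only boundedly often before the inequality splits across a critical subspace.

Several ingredients have well-known sources. Mass transport entered Brascamp--Lieb theory with Barthe \cite{Ba}, and the use of the Monge--Amp\`ere equation against a conserved positive tensor is due to Serre \cite{Serre}. Our convex function plays the role of the polynomial in \cite{Guth} and \cite{Zhang}. Splitting across critical subspaces is from the linear theory \cite{BCCT}. The enlargement of a system of equations by Jacobian minors is reminiscent of Kohn's algorithm \cite{Kohn}, and the averaging over dyadic grids is that of \cite{NTV}.

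We end this section with two applications.

\subsection{Application 1: Endpoint multilinear restriction}
\begin{corollary}
Let $S_1,\dots,S_n$ be compact pieces of hypersurfaces in $\R^n$, such that any choice of one normal to each is linearly independent. Suppose that they are all real-analytic, or that they are all smooth and have finite order of contact with every line. Then
$$\Bigl\|\prod_{j=1}^n\widehat{g_jd\sigma_j}\Bigr\|_{L^{2/(n-1)}(\R^n)}\lesssim\prod_{j=1}^n\|g_j\|_{L^2(S_j)}.$$
\end{corollary}
\begin{proof}
By compactness we may work near a tuple of points, where the datum is that of the Loomis--Whitney inequality. If a critical subspace $W$ is not in general position with $V_j$, then $V_j\subset W$. Degeneracy of $S_j$ along $W$ would then give contact of infinite order with the lines in $W^\perp$. So one of Theorems \ref{main} and \ref{smooth} applies.
\end{proof}
The same goes for all of Finner's inequalities \cite{Fi}. For instance, if $S_1,\dots,S_5$ are small analytic surfaces in $\R^5$ tangent to the planes $\langle e_j,e_{j+1}\rangle$, with indices modulo $5$, then $\|\prod_jE_jg_j\|_1\lesssim\prod_j\|g_j\|_2$. Here there is only one admissible exponent $\mathbf p$, and every proper nonzero coordinate subspace is critical.

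\subsection{Application 2: Convolution inequalities for extension operators}
The convolution identities of \cite{BI} and \cite{BNS} involve squares of extension operators. For other powers we have the following inequality.
\begin{corollary}
Let $m\geq2$, let the $\Sigma_j$ be real-analytic, and suppose that
$$(f_1\circ L_1)^{p_1}*\cdots*(f_m\circ L_m)^{p_m}(0)\lesssim\prod_j\Bigl(\int f_j\Bigr)^{p_j}$$
for all nonnegative $f_j$. Then, for small enough $U_j$,
$$\bigl\||E_1g_1|^{2p_1}*\cdots*|E_mg_m|^{2p_m}\bigr\|_\infty\lesssim\prod_j\|g_j\|_2^{2p_j}.$$
\end{corollary}
\begin{proof}
Modulating $g_1$, we need only consider the value at the origin. This is an integral over the subspace $\pi=\{x_1+\cdots+x_m=0\}$ of $(\R^n)^m$. If $\pi_j:\pi\to\R^n$ is the $j$th coordinate map, then $(E_jg_j)\circ\pi_j$ is the extension operator for the analytic immersion $\pi_j^*\Sigma_j$. Now apply Theorem \ref{main} on $\pi$.
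\end{proof}

\section{The proof of Theorem \ref{main}}

\subsection{A local inequality with parameters}
A \textit{system} consists of maps $q_j=(q_{j,1},\dots,q_{j,k_j})$, defined for $(\xi,\theta)$ near the origin in $\R^n\times\R^{n'}$, such that $q_j(0,0)=0$ and the vectors $\nabla q_{j,i}(0,0)$ form a basis of $V_j$. Gradients are taken in $\xi$, and we allow $0\leq k_j\leq n$.

A \textit{wave} is a function $u\in L^2(\R^n\times\Omega)$, where $\Omega$ is a $\sigma$-finite measure space equipped with a measurable map $\theta:\Omega\to\R^{n'}$. We write $|u(x)|$ for the $L^2(\Omega)$ norm and $\|u\|$ for the full $L^2$ norm. We say that $u$ has \textit{spectrum in} $Y$ if $\widehat u(\xi,\omega)=0$ unless $(\xi,\theta(\omega))\in Y$.

\begin{proposition}\label{local}
Suppose that \eqref{finite} holds and that the system is real-analytic. There is $\delta>0$ such that
\begin{equation}\label{loc}
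\int_B\prod_j|u_j|^{2p_j}\lesssim\prod_j\bigl(R^{-k_j}\|u_j\|^2\bigr)^{p_j}
\end{equation}
whenever $B$ is a ball of radius $R\geq1$ and each $u_j$ has spectrum in $\{|\xi|,|\theta|\leq\delta,\;|q_j|\leq R^{-1}\}$.
\end{proposition}

For bounded $R$ this follows from Bernstein's inequality. By covering $B$ with smaller balls we may always replace $R^{-1}$ with $CR^{-1}$ in the hypothesis.

To deduce Theorem \ref{main}, let $q_j$ be defining functions for $-S_j$. Let $u_j=\varphi(\cdot/R)E_jg_j$, where $\varphi$ is a Schwartz function with compact Fourier support and $\varphi\geq1$ on the unit ball. The integral of $|E_jg_j|^2$ over any translate of $V_j^\perp$ is $O(\|g_j\|_2^2)$ by Plancherel's theorem (see \cite[Theorem 1]{BNS}). Hence $\|u_j\|^2\lesssim R^{k_j}\|g_j\|_2^2$, and we let $R\to\infty$.

We prove Proposition \ref{local} by induction on $n$. The inductive hypothesis is used only in the next lemma, which is vacuous when $n=1$.

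\subsection{Splitting across a critical subspace}
Fix a critical subspace $W_0$, and set $a_j=\dim(V_j\cap W_0)$ and $b_j=k_j-a_j$. Let $W=e^AW_0$ with $A$ skew-symmetric. If $a_j\geq1$, let $\mathcal Z_j(W)$ be the set of differential operators
$$Zf=\langle\nabla q_{j,i_1}\wedge\cdots\wedge\nabla q_{j,i_{b_j}}\wedge\nabla f,\mathbf z\rangle,$$
where $\mathbf z$ is a unit vector in $\Lambda^{b_j+1}W^\perp$. If $a_j=0$, let $\mathcal Z_j(W)$ be empty.

\begin{lemma}\label{split}
There are $d(W_0)\geq1$ and $\delta(W_0)>0$ with the following property. Inequality \eqref{loc} holds, uniformly in $|A|\leq\delta(W_0)$, whenever each $u_j$ has spectrum in the set where $|\xi|,|\theta|\leq\delta(W_0)$ and
$$|Z_1\cdots Z_lq_{j,i}|\leq R^{-1}\quad\mbox{for all }i,\;0\leq l\leq d(W_0)\mbox{ and }Z_1,\dots,Z_l\in\mathcal Z_j(W).$$
\end{lemma}
\begin{proof}
Write $\xi=e^A(\xi_1+\xi_2)$ with $\xi_1\in W_0$ and $\xi_2\in W_0^\perp$, and regard $A$ as a further parameter. Fix $j$ and drop it from the notation. Let $V''$ be the projection of $V$ onto $W_0^\perp$. Order the equations so that the gradients of $t:=(q_1,\dots,q_b)$ at the origin project to a basis of $V''$. Let $\zeta$ be the component of $\xi_2$ in $(V+W_0)^\perp$. Then $(\xi_1,\zeta,t)$ are analytic coordinates near the origin. In them the remaining $a$ equations take the form $G(\xi_1,\zeta,t)$, with the parameters suppressed.

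Suppose that $a\geq1$. Each coordinate field $\partial_{\zeta_s}$ is a nonvanishing multiple of an element of $\mathcal Z(W)$: take $\mathbf z$ to be the image under $e^A$ of the wedge of an orthonormal basis of $V''$ with the $s$th basis vector of $(V+W_0)^\perp$. So on the spectrum $|t|\lesssim R^{-1}$, and $|\partial_\zeta^\alpha G|\lesssim R^{-1}$ for $|\alpha|\leq d(W_0)$.

Consider the ring of analytic germs in all of these variables and parameters and a further copy $z$ of $\zeta$, with maximal ideal $\mathfrak m$. It is Noetherian. So the ideal $\mathcal I$ generated by the components of the $\partial^\alpha_\zeta G$ with $\alpha\neq0$ is generated by those with $|\alpha|\leq d(W_0)$, for a suitable $d(W_0)$. By Taylor's formula the components of $G(\xi_1,\zeta+z,t)-G(\xi_1,\zeta,t)$ lie in $\mathcal I+\mathfrak m^l$ for every $l$. By Krull's intersection theorem they lie in $\mathcal I$. Taking $z=-\zeta$ gives
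\begin{equation}\label{bautin}
|G(\xi_1,\zeta,t)-G(\xi_1,0,t)|\lesssim\sum_{1\leq|\alpha|\leq d(W_0)}|\partial_\zeta^\alpha G(\xi_1,\zeta,t)|
\end{equation}
near the origin. Hence $q'(\xi_1):=G(\xi_1,0,0)$ is $O(R^{-1})$ on the spectrum.

At the origin the components of $G-(\partial_tG)t$ have independent gradients lying in $V$. Their projections onto $W_0^\perp$ are the components of $\partial_\zeta G$, which lie in both $V''$ and $(V'')^\perp$ and so vanish. Thus the gradients of $q'$ at the origin form a basis of $V\cap W_0$.

Since $W_0$ is critical, the subspaces $V_j\cap W_0$ of $W_0$ satisfy \eqref{finite}, as do the subspaces $V_j''$ of $W_0^\perp$. Write $x=e^A(x_1+x_2)$. For fixed $x_2$, the inductive hypothesis for the system $(q_j')$ bounds the integral in $x_1$ by
$$C\prod_j\bigl(R^{-a_j}\|u_j(\cdot,x_2)\|^2\bigr)^{p_j}.$$
By Plancherel's theorem, $\|u_j(\cdot,x_2)\|$ is the pointwise norm of the partial Fourier transform of $u_j$ in $x_1$. This is a wave on $W_0^\perp$ with parameters $(\xi_1,\theta,A)$, on whose spectrum $|t_j|\lesssim R^{-1}$. The inductive hypothesis for the system $(t_j)$ now bounds the integral in $x_2$ and gives \eqref{loc}.
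\end{proof}

\subsection{Equations and weights}
Given an orthonormal basis $\mathbf e=(e_1,\dots,e_n)$, let $W_i$ be the span of $e_1,\dots,e_i$, and let
$$J_j=\{i:\dim(V_j\cap W_i)>\dim(V_j\cap W_{i-1})\}.$$
The coordinates indexed by $J_j$ map $V_j$ isomorphically onto $\R^{k_j}$, by triangularity. We may therefore choose $\delta(\mathbf e)>0$ so that
\begin{equation}\label{minor}
\bigl|\det\bigl(\langle\nabla q_{j,l}(\xi,\theta),e^Ae_i\rangle\bigr)_{l\leq k_j,\,i\in J_j}\bigr|\gtrsim1\quad\mbox{for }|A|,|\xi|,|\theta|\leq\delta(\mathbf e),
\end{equation}
and so that $\delta(\mathbf e)\leq\delta(W_i)$ whenever $W_i$ is critical. Cover the orthogonal group with finitely many of the sets $\{e^A\mathbf e:|A|<\delta(\mathbf e)\}$. Let $d\geq1$ bound the numbers $d(W_i)$ that arise. Take $\delta$ so small that $4\delta\leq\delta(\mathbf e)$ for each of them, and so that Zhang's theorem applies in Lemma \ref{kakeya} below.

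Let $\mathcal Q_{j,0}$ be the span of the $q_{j,i}$. Let $\mathcal Q_{j,l+1}$ be spanned by $\mathcal Q_{j,l}$ and the components of all the multivectors
$$\nabla q_{j,i_1}\wedge\cdots\wedge\nabla q_{j,i_b}\wedge\nabla f,\qquad b\geq0,\quad f\in\mathcal Q_{j,l}.$$
Then $\mathcal Q_j:=\mathcal Q_{j,d}$ is a finite-dimensional space of functions on $\{|\xi|,|\theta|\leq4\delta\}$. Fix an inner product on it for which $|\nabla f|\leq\|f\|$. When these functions are used as symbols we multiply them by a fixed cutoff in $\xi$ that equals $1$ for $|\xi|\leq3\delta$.

Let $\mathbf K=(K_j)$ be subspaces with $\mathcal Q_{j,0}\subseteq K_j\subseteq\mathcal Q_j$. For $R\geq1/\delta$ we say that the $u_j$ are \textit{$\mathbf K$-waves at scale $R$} if they have spectra in
$$Y_j(R)=\{|\xi|\leq\delta+R^{-1},\;|\theta|\leq\delta,\;|f(\xi,\theta)|\leq R^{-1}\|f\|\mbox{ for all }f\in K_j\}.$$
We shall prove \eqref{loc} for $\mathbf K$-waves at scale $R$, with a constant independent of $\mathbf K$, by \textit{downward induction on} $\sum_j\dim K_j$. The case $K_j=\mathcal Q_{j,0}$ is Proposition \ref{local}. From now on we fix $\mathbf K$ and assume the claim for all larger total dimensions, if there are any.

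Fix an orthonormal basis of $K_j$. For a positive semidefinite matrix $H$ define the function of $(\xi,\theta)$
$$\sigma_j(H)=\sum_\Gamma\det(\Gamma^*H\Gamma),$$
where $\Gamma$ runs over the $n\times k_j$ matrices whose columns are the gradients of a $k_j$-element subset of the basis. This is nonnegative, monotone in $H$, and homogeneous of degree $k_j$. Let $\Delta_0$ be the least positive value of $\Delta$, or $1$ if there is none.

\begin{lemma}\label{algebra}
Let $H$ have eigenvalues $0<\lambda_1\leq\cdots\leq\lambda_n$. There are numbers $\Lambda_j\geq\lambda_1^{k_j}$ such that, for $|\xi|,|\theta|\leq3\delta$,
$$\sigma_j(H)\gtrsim\Lambda_j\quad\mbox{and}\quad\prod_j\Lambda_j^{p_j}\geq(\det H)^{P-1}.$$
Moreover, for each $i<n$ one of the following holds.
\begin{enumerate}
\item[(a)] $\prod_j\Lambda_j^{p_j}\geq(\lambda_{i+1}/\lambda_i)^{\Delta_0}(\det H)^{P-1}$.
\item[(b)] There is a subspace $W=e^AW_0$, with $W_0$ one of the finitely many critical subspaces above and $|A|\leq\delta(W_0)$, such that for all $j$
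$$\sigma_j(H)\gtrsim\Lambda_j\frac{\lambda_{i+1}}{\lambda_i}s_j^2,\qquad s_j:=\sup\{|Zf|:Z\in\mathcal Z_j(W),\;f\in K_j,\;\|f\|\leq1\}.$$
Here $s_j=0$ if $\mathcal Z_j(W)$ is empty.
\end{enumerate}
\end{lemma}
\begin{proof}
Write an ordered eigenbasis of $H$ as $e^A\mathbf e$, with $\mathbf e$ from our finite cover. Set $\lambda^J=\prod_{i\in J}\lambda_i$ and $\Lambda_j=\lambda^{J_j}$. Since $|J_j\cap[1,i]|=\dim(V_j\cap W_i)$ and $\Delta(\R^n)=0$, summation by parts gives
$$\prod_j\Lambda_j^{p_j}=(\det H)^{P-1}\prod_{i<n}(\lambda_{i+1}/\lambda_i)^{\Delta(W_i)}.$$
This proves the lower bound for the product, and shows that (a) holds unless $W_i$ is critical.

Form the matrix whose columns are the gradients of the basis of $K_j$, expressed in the eigenbasis, and let $v_1,\dots,v_n$ be its rows. By the Cauchy--Binet formula,
$$\sigma_j(H)=\sum_{|J|=k_j}\lambda^J\Bigl|\bigwedge_{l\in J}v_l\Bigr|^2.$$
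The rows are bounded, and those indexed by $J_j$ are uniformly independent by \eqref{minor}. Hence $\sigma_j(H)\gtrsim\Lambda_j$.

Suppose that $W_0=W_i$ is critical and that $a_j\geq1$, and put $s^2=\sigma_j(H)\lambda_i/(\Lambda_j\lambda_{i+1})$. Let $l\in J_j$ and $l'\notin J_j$ with $l\leq i<l'$. The term $J=(J_j\setminus\{l\})\cup\{l'\}$ shows that $v_{l'}$ is within $O(s)$ of the span of the rows in $J_j\setminus\{l\}$. This holds for every such $l$, so $v_{l'}$ is within $O(s)$ of the span of the $b_j$ rows in $J_j\cap(i,n]$. The last $n-i$ rows are therefore within $O(s)$ of a matrix of rank at most $b_j$, and their minors of order $b_j+1$ are $O(s)$. Thus $s_j\lesssim s$, which is (b).
\end{proof}

\subsection{Concentrated cubes}
We fix the exponents
$$\eps=(10n)^{-2},\qquad\gamma=\frac{\eps}{4n},\qquad\gamma'=\frac{\gamma}{2n}\min(\Delta_0,p_1,\dots,p_m),\qquad\beta=\frac{\gamma'}{4P}.$$
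Let $\psi$ have Fourier support in $B(0,1/2)$ and satisfy $\psi(x)\sim\langle x\rangle^{-10/\eps}$ and $|\partial^\alpha\psi|\lesssim_\alpha\psi$. Such a function is obtained by convolving $\langle x\rangle^{-10/\eps}$ with a suitable nonnegative Schwartz function.

The side of a cube will always be a power of two, at least $1/\delta$. For a cube $Q$ with centre $c_Q$ and side $r$, put $\psi_Q=\psi((\cdot-c_Q)/r)$ and
$$m(Q)=m(Q;u)=\prod_j\bigl(r^{-k_j}\|\psi_Qu_j\|^2\bigr)^{p_j}.$$
If the $u_j$ are $\mathbf K$-waves at scale $R\geq2r$, then the $\psi_Qu_j$ are $\mathbf K$-waves at scale $r$.

The next lemma is the standard induction-on-scales step of \cite{BCT}, \cite{BBFL}. It rests on Zhang's theorem \cite{Zhang}, which states that under \eqref{finite},
\begin{equation}\label{zhang}
\int_{\R^n}\prod_j\Bigl(\sum_{T\in\mathbb T_j}c_T\mathbf 1_T\Bigr)^{p_j}\lesssim\ell^n\prod_j\Bigl(\sum_{T\in\mathbb T_j}c_T\Bigr)^{p_j}
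\end{equation}
whenever $c_T\geq0$ and $\mathbb T_j$ consists of $\ell$-neighbourhoods of $k_j$-planes with directions sufficiently close to $V_j$. By approximation, the sums may be replaced with integrals against positive measures.

\begin{lemma}\label{kakeya}
Let the $u_j$ be $\mathbf K$-waves at scale $R$, and partition a cube $Q$ of side $r\leq R$ into cubes $Q'$ of side $\ell$. If $c>0$ and $\ell\geq r^c$, then $\sum_{Q'}m(Q')\lesssim_cm(Q)$. In all cases
$$\sum_{Q'}m(Q')+\int_Q\prod_j|u_j|^{2p_j}\lesssim(\log r)^Cm(Q).$$
\end{lemma}
\begin{proof}
By iteration, and Bernstein's inequality on cubes of bounded side, it suffices to prove the first claim for $\ell\geq r^{1/2}$. Fix $j$, drop it from the notation, and let $v=\psi_Qu$. Comparing $\psi_{Q'}$ with $\psi_Q$ near to and far from $Q$, we have
$$\|\psi_{Q'}u\|^2\lesssim\|\psi_{Q'}v\|^2+(\ell/r)^n\|v\|^2.$$
Decompose $v=\sum_Iv_I$ over frequency cubes $I$ of side $r^{-1/2}$. By orthogonality, $\|\psi_{Q'}v\|^2\lesssim\sum_I\|\psi_{Q'}v_I\|^2$.

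Fix $I$ and $\omega$. Let $V'$ be the span of the gradients of $q$ at a point of the Fourier support of $v_I(\cdot,\omega)$. By Taylor's formula, the projection of this support onto $V'$ has diameter $O(1/r)$. Bernstein's inequality on the translates of $V'$ gives $|v_I(y+t,\omega)|^2\lesssim r^{-k}h(y)$ for $y\perp V'$ and $t\in V'$, where $\int h=\|v_I(\cdot,\omega)\|_2^2$. Hence for $x\in Q'$,
$$\ell^{-k}\|\psi_{Q'}v_I(\cdot,\omega)\|_2^2\lesssim r^{-k}\int_{(V')^\perp}h(y)\bigl\langle\operatorname{dist}(x,y+V')/\ell\bigr\rangle^{-n-1}dy.$$
The right-hand side is dominated by a superposition of indicators of $\ell$-neighbourhoods of translates of $V'$, with total weight $O(r^{-k}\int h)$.

The term $\ell^{-k}(\ell/r)^n\|v\|^2$ is dominated in the same way by covering $Q$ with $O((r/\ell)^{n-k})$ parallel slabs. Summing over $I$ and $\omega$, the total weight is $O(r^{-k}\|v\|^2)$. The claim now follows from \eqref{zhang}.
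\end{proof}

For a positive semidefinite $H$ let
$$\mathcal S_j(Q,H)=\int_\Omega\int_{\R^n}\sigma_j(H)\,|\widehat{\psi_Qu_j}|^2d\xi\,d\omega.$$
Lemma \ref{algebra} shows that for positive definite $H$,
\begin{equation}\label{lower}
\prod_j\mathcal S_j(Q,H)^{p_j}\gtrsim(\det H)^{P-1}\prod_j\|\psi_Qu_j\|^{2p_j}=(|Q|\det H)^{P-1}m(Q).
\end{equation}
We call a cube $Q$ of side $r$ \textit{concentrated} if there is a positive definite $H$ with eccentricity $\lambda_n/\lambda_1\geq r^\gamma$ for which
\begin{equation}\label{conc}
\prod_j\mathcal S_j(Q,H)^{p_j}\leq r^{\gamma'}(|Q|\det H)^{P-1}m(Q).
\end{equation}

\begin{lemma}\label{stop}
Let the $u_j$ be nonzero $\mathbf K$-waves at scale $R$, and let $Q$ be a concentrated cube of side $r\leq R/2$. If $\mathcal C$ is any collection of dyadic subcubes of $Q$ with a common side at least $r^{1/2}$, then
$$\sum_{Q'\in\mathcal C}\int_{Q'}\prod_j|u_j|^{2p_j}\lesssim\sum_{Q'\in\mathcal C}m(Q')+r^{-\beta}m(Q).$$
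\end{lemma}
\begin{proof}
By Lemma \ref{kakeya} we may assume that $r$ is large. Let $v_j=\psi_Qu_j$, take $H$ as in \eqref{conc}, and choose $i$ with $\lambda_{i+1}/\lambda_i\geq r^{\gamma/n}$. Alternative (a) of Lemma \ref{algebra} contradicts \eqref{conc}, so (b) holds. Every $\mathcal S_j(Q,H)$ is $\gtrsim\Lambda_j\|v_j\|^2$, so \eqref{conc} also gives $\mathcal S_j(Q,H)\lesssim r^{\gamma/2n}\Lambda_j\|v_j\|^2$. Hence
$$\iint s_j^2|\widehat{v_j}|^2\lesssim r^{-\gamma/2n}\|v_j\|^2.$$
Let $\tau=r^{-\gamma/8n}$ and $X_j=Y_j(r)\cap\{s_j\leq\tau\}$. Write $v_j=v_j'+v_j''$, where $\widehat{v_j'}$ is the restriction of $\widehat{v_j}$ to $X_j$. Then $\|v_j''\|\lesssim\tau\|v_j\|$.

We claim that for a power of two $\ell\sim\tau^{-1/4d}$ and every cube $Q''$ of side $\ell$,
\begin{equation}\label{small}
\int_{Q''}\prod_j|v_j'|^{2p_j}\lesssim m(Q'';v').
\end{equation}
Write $\|f\|_{X_j}=\sup_{X_j}|f|$ and $\kappa=1/2d$. There are two cases.

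Suppose first that for some $j$ there is a unit vector $f\in\mathcal Q_j$, orthogonal to $K_j$, with $\|f\|_{X_j}\leq\tau^\kappa$. Adjoin $f$ to $K_j$, and call the result $\mathbf K'$. The functions $\psi_{Q''}v_j'$ are $\mathbf K'$-waves at scale $\ell$, so \eqref{small} follows from the downward induction.

Otherwise, for every $j$ and every $f\in\mathcal Q_j$, the component $f^\perp$ of $f$ orthogonal to $K_j$ satisfies
$$\|f^\perp\|\leq\tau^{-\kappa}\|f^\perp\|_{X_j}\leq\tau^{-\kappa}(\|f\|_{X_j}+\tau\|f\|).$$
For $Z\in\mathcal Z_j(W)$ we therefore have
$$\|Zf\|_{X_j}\lesssim\tau\|f\|+\|f^\perp\|\lesssim\tau^{-\kappa}(\|f\|_{X_j}+\tau\|f\|).$$
The functions $Z_1\cdots Z_lq_{j,i}$ with $l\leq d$ form a bounded subset of $\mathcal Q_j$. By induction on $l$ they are $O(\tau^{1-l\kappa})=O(\tau^{1/2})$ on $X_j$. They are thus $O(1/\ell)$ on the spectrum of $\psi_{Q''}v_j'$, and \eqref{small} follows from Lemma \ref{split}.

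Since $\ell$ is at least a fixed power of $r$, summing \eqref{small} with Lemma \ref{kakeya} gives $\int_{Q'}\prod_j|v_j'|^{2p_j}\lesssim m(Q';v')$ for $Q'\in\mathcal C$. Now use $|u_j|\lesssim|v_j'|+|v_j''|$ on $Q$, together with
$$\|\psi_{Q'}v_j'\|\leq\|\psi_{Q'}v_j\|+\|\psi_{Q'}v_j''\|,$$
and expand the products. The term $m(Q';v)$ is $O(m(Q'))$. Every other term involves $\mathbf K$-waves at scale $r$ with norms at most $\|v_j\|$, at least one of which is some $v_j''$. By Lemma \ref{kakeya} these contribute in total
$$O\bigl((\log r)^C\tau^{2\min_jp_j}m(Q)\bigr)=O(r^{-\beta}m(Q)).\qedhere$$
\end{proof}

\subsection{An approximate conservation law}
Let the $u_j$ be nonzero $\mathbf K$-waves at scale $R$. We may assume that $R$ is a large power of four. We may also assume that
\begin{equation}\label{pointwise}
|f(D)u_j|\lesssim R^{-1}\|f\|\,|u_j|\quad\mbox{pointwise, for }f\in K_j.
\end{equation}
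Indeed, let $\mathbf f$ be the list of our basis of $K_j$, and replace $u_j$ with the wave $\bigl((R\,\mathbf f(D)/2)^\alpha u_j\bigr)_\alpha$, indexed by all multi-indices $\alpha$. This satisfies \eqref{pointwise}, has the same spectrum and comparable norm, and is pointwise larger.

Let $r_0=R^{1/2}$, let $r_{\nu+1}$ be the largest power of two not exceeding $r_\nu^{1-\eps}$, and let $N$ be the last index with $r_N\geq R_0$. Here $R_0$ is a large constant, and the implicit constants in this subsection do not depend on it. Fix a translate of the dyadic grid. If $Q$ is a grid cube of side $r=r_\nu$ with $\nu<N$, its \textit{children} are the grid cubes of side $r_{\nu+1}$ inside $Q$ that are at distance at least $r^{1-\eps/4}$ from $\partial Q$.

Let $\phi$ be a convex function on $\R^n$, so that $\nabla^2\phi$ is a positive semidefinite matrix-valued measure. Define
$$H_Q=|Q|^{-1}\nabla^2\phi(9Q),\qquad\mathcal S_j(Q)=\mathcal S_j(Q,H_Q),\qquad\mathcal B_j(Q)=\|H_Q\|^{k_j}\|\psi_Qu_j\|^2.$$

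\begin{lemma}\label{conservation}
For grid cubes $Q$ of side $r=r_\nu$ with $\nu<N$ there are numbers $0\leq\mathcal E_j(Q)\lesssim\mathcal B_j(Q)$ such that, summing over the children $Q'$ of $Q$,
\begin{align}
\sum_{Q'}\mathcal S_j(Q')&\lesssim\mathcal E_j(Q),\label{dominate}\\
\sum_{Q'}\mathcal E_j(Q')&\leq\mathcal E_j(Q)+Cr^{-\eps/2}\mathcal B_j(Q)\qquad(\nu<N-1).\label{conserve}
\end{align}
\end{lemma}
It is essential that $\mathcal E_j(Q)$ appears in \eqref{conserve} with constant $1$.

\begin{proof}
We drop the index $j$, and begin with three preliminaries.

\textit{Hessian determinants.} Let $\varphi_0,\varphi_1$ be smooth convex functions on a cube of side $O(r)$ in $\R^k$, with gradients bounded by $L$. Let $g$ be smooth and supported in the interior of the cube. Then
\begin{equation}\label{MA}
\int\det\nabla^2\varphi_0\lesssim L^k,\qquad\Bigl|\int g\,(\det\nabla^2\varphi_1-\det\nabla^2\varphi_0)\Bigr|\lesssim rL^{k-1}\|\nabla^2g\|_\infty\|\varphi_1-\varphi_0\|_\infty.
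\end{equation}
The first bound holds because $\nabla\varphi_0$ is injective where its Jacobian is nonzero. The second is a real form of the Chern--Levine--Nirenberg inequality \cite{CLN}. To prove it, let $\varphi_s=(1-s)\varphi_0+s\varphi_1$. The cofactor matrix of a Hessian is symmetric and divergence-free, so
$$\frac{d}{ds}\int g\det\nabla^2\varphi_s=\int(\varphi_1-\varphi_0)\operatorname{tr}\bigl(\operatorname{cof}(\nabla^2\varphi_s)\nabla^2g\bigr).$$
The cofactor matrix is positive semidefinite, and so is bounded by its trace. Each of its diagonal entries has integral $O(rL^{k-1})$, by the first bound applied on coordinate slices.

\textit{Smoothing.} Let $\Phi_\nu$ be the probability density proportional to $\langle z/r_\nu\rangle^{-n-2}\chi(z/r_\nu^{1+\eps/2})$. Here $\chi\geq0$ is an even bump function, supported in the unit ball and equal to $1$ on $B(0,1/2)$. Set $\phi_\nu=\phi*\Phi_\nu$.

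Put $L=r\|H_Q\|$. By Poincar\'e's inequality and the interior gradient bound for convex functions (see \cite[Chapter 6]{EG}), we may subtract an affine function so that $|\nabla\phi|\lesssim L$ on $3Q$. For $\nu'\in\{\nu+1,\nu+2\}$ we then have on $2Q$ that
\begin{equation}\label{smoothing}
|\nabla\phi_{\nu'}|\lesssim L,\qquad|\phi_{\nu'}-\phi|\lesssim Lr_{\nu'},\qquad|\partial^\alpha\nabla^2\phi_{\nu'}|\lesssim_\alpha Lr_{\nu'}^{-1-|\alpha|}.
\end{equation}
Let $0\leq\chi_Q\leq1$ be supported in $Q$, equal to $1$ at the points of $Q$ at distance at least $\frac12r^{1-\eps/4}$ from $\partial Q$, and smooth at scale $r^{1-\eps/4}$.

\textit{The Wigner distribution.} For a real symbol $a(x,\xi,\theta)$ let
$$\mu(a)=\int_\Omega\langle\Op(a)u,u\rangle\,d\omega,$$
where $\Op$ denotes Weyl quantisation. Say that $a$ has \textit{size} $T$ if, uniformly in $\theta$,
$$|\partial_x^\alpha\partial_\xi^{\alpha'}a|\lesssim_{\alpha,\alpha'}T\,\psi_Q(x)^2\,r^{-(1-2\eps)|\alpha|+2\eps|\alpha'|}.$$
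After rescaling, this is a standard semiclassical symbol class with order function $\psi_Q^2$ and parameter $h=r^{-1+4\eps}$. The composition formula, the $L^2$ boundedness theorem and the sharp G\aa rding inequality \cite[Chapter 4]{Zw} give the following for such $a$:
\begin{enumerate}
\item[(i)] $|\langle\Op(a)v,v'\rangle|\lesssim T\|\psi_Qv\|\|\psi_Qv'\|$;
\item[(ii)] if $a\geq0$, then $\mu(a)\geq-CTh\|\psi_Qu\|^2$;
\item[(iii)] for unit $f\in K$, the symbol of $2\pi i[f(D),\Op(a)]$ is $\nabla f\cdot\nabla_xa$ plus a symbol of size $Th^2$;
\item[(iv)] $\mathcal S(Q')=\mu(\psi_{Q'}^2\sigma(H_{Q'}))+O(h\|H_{Q'}\|^k\|\psi_Qu\|^2)$ for each child $Q'$.
\end{enumerate}
By (i), (iii) and \eqref{pointwise}, and since $R\geq r^2$,
\begin{equation}\label{transport}
|\mu(\nabla f\cdot\nabla_xa)|\lesssim Th^2\|\psi_Qu\|^2.
\end{equation}
There are $O(r^{n\eps})$ children, and $H_{Q'}\lesssim r^{n\eps}H_Q$ for each of them. Together with \eqref{smoothing}, this shows that every symbol below has size $r^{1/10}\|H_Q\|^k$. It also shows that
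\begin{equation}\label{crudeB}
\sum_{Q'}\mathcal B(Q')\lesssim r^{1/10}\mathcal B(Q),
\end{equation}
because $\sum_{Q'}\psi_{Q'}^2\lesssim\psi_Q^2$. In particular, all errors coming from (ii) and (iv) are $O(r^{-1/2}\mathcal B(Q))$.

We now define
$$\mathcal E(Q)=\mu\bigl(\chi_Q\,\sigma(\nabla^2\phi_{\nu+1})\bigr)+r^{-1/4}\mathcal B(Q).$$
This is nonnegative by (ii), provided $R_0$ is large.

\textit{Proof of \eqref{dominate}.} Let $r'=r_{\nu+1}$. If $|x-c_{Q'}|\leq\frac14(r')^{1+\eps/2}$, then $\chi_Q(x)=1$ and
$$H_{Q'}\lesssim\langle(x-c_{Q'})/r'\rangle^{n+2}\,\nabla^2\phi_{\nu+1}(x).$$
For all other $x$ we have $\psi_{Q'}^2(x)\lesssim r^{-5}\psi_Q^2(x)$. Since $\sigma$ is monotone and homogeneous, the decay of $\psi$ gives
$$\sum_{Q'}\psi_{Q'}^2\sigma(H_{Q'})\leq C\chi_Q\,\sigma(\nabla^2\phi_{\nu+1})+Cr^{-1}\|H_Q\|^k\psi_Q^2.$$
Now \eqref{dominate} follows from (ii) and (iv).

\textit{Averaging over planes.} Fix one of the matrices $\Gamma=\Gamma(\xi,\theta)$ in the definition of $\sigma$. Let $\eta$ be a probability density on $\R^k$, supported in $\{|t|\leq cr\}$ and smooth at scale $r$, where $c$ is a small constant. For a symbol $a$ supported in $x\in Q$, put
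$$\bar a(x,\xi,\theta)=\int a(x+\Gamma t,\xi,\theta)\eta(t)dt.$$
If $a$ has size $T$, then so does $a(x+\Gamma t,\xi,\theta)$ for $|t|\leq cr$. The columns of $\Gamma$ are gradients of unit vectors in $K$, so integrating \eqref{transport} along the segment from $0$ to $t$ gives
$$|\mu(a)-\mu(\bar a)|\lesssim Trh^2\|\psi_Qu\|^2.$$
Apply (ii) to $C(\sup|\bar a|)\psi_Q^2\pm\bar a$. For $T=r^{1/10}\|H_Q\|^k$ we conclude that
\begin{equation}\label{average}
|\mu(a)|\lesssim(\sup|\bar a|)\|\psi_Qu\|^2+r^{-1/2}\mathcal B(Q).
\end{equation}
The Hessian of the convex function $t\mapsto\phi_{\nu'}(x+\Gamma t)$ is $\Gamma^*\nabla^2\phi_{\nu'}\Gamma$. So for $a=\chi_Q\det(\Gamma^*\nabla^2\phi_{\nu+1}\Gamma)$, the first part of \eqref{MA} gives $|\bar a|\lesssim(L/r)^k=\|H_Q\|^k$. Summing \eqref{average} over $\Gamma$, we obtain $\mathcal E(Q)\lesssim\mathcal B(Q)$.

\textit{Proof of \eqref{conserve}.} Since $\sum_{Q'}\chi_{Q'}\leq\chi_Q$, property (ii) and \eqref{crudeB} give
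$$\sum_{Q'}\mathcal E(Q')\leq\mu\bigl(\chi_Q\,\sigma(\nabla^2\phi_{\nu+2})\bigr)+Cr^{-1/8}\mathcal B(Q).$$
It remains to replace $\phi_{\nu+2}$ with $\phi_{\nu+1}$, which is trivial if $k=0$. Otherwise take
$$a=\chi_Q\bigl(\det(\Gamma^*\nabla^2\phi_{\nu+2}\Gamma)-\det(\Gamma^*\nabla^2\phi_{\nu+1}\Gamma)\bigr),$$
and apply the second part of \eqref{MA} with $g(t)=\chi_Q(x+\Gamma t)\eta(t)$. By \eqref{smoothing},
$$|\bar a|\lesssim rL^{k-1}\cdot r^{-k-2+\eps/2}\cdot Lr_{\nu+1}\leq r^{-\eps/2}\|H_Q\|^k.$$
Summing \eqref{average} over $\Gamma$ completes the proof.
\end{proof}

\subsection{The transport argument}
Call a point \textit{deep} if, for every $\nu<N$, the grid cube of side $r_{\nu+1}$ containing it is a child of the one of side $r_\nu$. Under a random translation of the grid, a given point fails to be deep with probability $O(\sum_\nu r_\nu^{-\eps/4})$. This is at most $1/2$ if $R_0$ is large. We may therefore fix a grid for which the deep points carry at least half of the integral in \eqref{loc}. By Lemma \ref{kakeya}, it is enough to show that
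\begin{equation}\label{goal}
\int_{\{x\in Q_0:\,x\text{ deep}\}}\prod_j|u_j|^{2p_j}\lesssim m(Q_0)
\end{equation}
for each grid cube $Q_0$ of side $r_0$.

Call a cube \textit{terminal} if it is concentrated or has side $r_{N-1}$. Let $\mathcal A$ be the smallest family that contains $Q_0$ and the children of each of its nonterminal members. Let $\mathcal L$ consist of the children of the terminal members of $\mathcal A$. Set $w_Q=1$ for $Q\in\mathcal L$, set $w_Q=r^{-\beta}$ for $Q\in\mathcal A$ of side $r$, and let
$$M=\sum_{Q\in\mathcal A\cup\mathcal L}w_Qm(Q).$$
Every deep point of $Q_0$ lies in a cube of $\mathcal L$. By Lemma \ref{stop}, and Lemma \ref{kakeya} for the cubes of bounded side $r_N$, the left-hand side of \eqref{goal} is $O(M)$. We must show that $M\lesssim m(Q_0)$.

Consider the probability density
$$F=M^{-1}\sum_{Q\in\mathcal A\cup\mathcal L}w_Qm(Q)|Q|^{-1}\mathbf 1_Q.$$
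By the theorems of Brenier and McCann \cite[Chapters 2 and 4]{Vi}, there is a convex function $\phi$ on $\R^n$ with $|\nabla\phi|\leq1$ whose gradient carries $F\,dx$ to normalised Lebesgue measure on the unit ball. The absolutely continuous part of $\nabla^2\phi$ has determinant $|B(0,1)|F$ almost everywhere on $\{F>0\}$. Since $\det^{1/n}$ is concave, monotone and homogeneous,
\begin{equation}\label{det}
|Q|\det H_Q\gtrsim w_Qm(Q)/M\qquad(Q\in\mathcal A\cup\mathcal L).
\end{equation}

Call a nonterminal cube $Q\in\mathcal A$ of side $r$ \textit{bad} if $H_Q$ has eccentricity at least $r^\gamma$. Let $\mathcal G$ consist of the cubes in $\mathcal A\cup\mathcal L$ that are not strictly contained in a bad cube. Let $\mathcal G_\nu$ consist of those in $\mathcal G\cap\mathcal A$ of side $r_\nu$. We claim that for every $j$ and $\nu$,
\begin{equation}\label{carleson}
\sum_{Q\in\mathcal G_\nu}\mathcal S_j(Q)+\sum_{Q\in\mathcal G\cap\mathcal L}\mathcal S_j(Q)\lesssim r_0^{-k_j}\|\psi_{Q_0}u_j\|^2.
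\end{equation}
Let $\mathcal N_\nu$ denote the first sum. Let $e_\nu$ be the sum of $\mathcal E_j(Q)$ over $\mathcal G_\nu$ and over the terminal cubes of $\mathcal G_0,\dots,\mathcal G_{\nu-1}$. The cubes of $\mathcal G_{\nu+1}$ are the children of those $Q\in\mathcal G_\nu$ that are neither terminal nor bad. For such $Q$, Lemma \ref{algebra} gives
$$\mathcal B_j(Q)\lesssim r_\nu^{k_j\gamma}\mathcal S_j(Q)\leq r_\nu^{\eps/4}\mathcal S_j(Q).$$
Lemma \ref{conservation} therefore yields
$$e_{\nu+1}\leq e_\nu+Cr_\nu^{-\eps/4}\mathcal N_\nu\quad\mbox{and}\quad\mathcal N_{\nu+1}\lesssim e_\nu.$$
As $\sum_\nu r_\nu^{-\eps/4}\lesssim1$, all the $e_\nu$ and $\mathcal N_\nu$ are $O(e_0+\mathcal N_0)=O(\mathcal B_j(Q_0))$. By \eqref{dominate}, the second sum in \eqref{carleson} is $O(\max_\nu e_\nu)$. Finally, $|\nabla\phi|\leq1$ implies that $\|H_{Q_0}\|\lesssim r_0^{-1}$. This proves \eqref{carleson}.

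Combining \eqref{lower} and \eqref{det}, we have
$$w_Q^{(P-1)/P}m(Q)\lesssim M^{(P-1)/P}\prod_j\mathcal S_j(Q)^{p_j/P}\qquad(Q\in\mathcal A\cup\mathcal L).$$
A bad cube is not concentrated, so for it \eqref{conc} fails with $H=H_Q$. In that case the last inequality improves by a factor of $r^{-\gamma'/P}=r^{-4\beta}$. Put $\Theta=M^{(P-1)/P}m(Q_0)^{1/P}$. H\"older's inequality and \eqref{carleson} give
$$\sum_{Q\in\mathcal G\cap\mathcal L}m(Q)\lesssim\Theta,\qquad\sum_{Q\in\mathcal G_\nu}w_Qm(Q)\lesssim r_\nu^{-\beta/P}\Theta,\qquad\sum_{\substack{Q\in\mathcal G_\nu\\Q\text{ bad}}}m(Q)\lesssim r_\nu^{-3\beta}\Theta.$$
Every cube of $\mathcal A\cup\mathcal L$ outside $\mathcal G$ lies in a bad cube $Q$ of some $\mathcal G_\nu$. By Lemma \ref{kakeya}, the cubes inside $Q$ contribute $O((\log r_\nu)^Cm(Q))$ to $M$. Summing over $\nu$, we find that $M\lesssim\Theta$. Since $M$ is finite, $M\lesssim m(Q_0)$.

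This proves \eqref{goal} and closes both inductions. Proposition \ref{local} and Theorem \ref{main} follow.

\section{Relaxing the analyticity hypothesis}
Here we prove Theorem \ref{smooth}. We claim that Proposition \ref{local} holds for smooth systems whose zero sets $S_j$ at $\theta=0$ satisfy (FT). Analyticity entered only in Lemma \ref{split}, so it suffices to reprove that lemma. We keep the notation of its proof, and evaluate at zero parameters.

The submanifold $\{\xi_1=0,\,t=0\}$ of $W_0^\perp$ has dimension $\dim(T_0S_j\cap W_0^\perp)$. Any submanifold as in the definition of degeneracy agrees with it to infinite order. Hence $S_j$ is degenerate along $W_0$ if and only if $G_j(0,\zeta,0)$ vanishes to infinite order at $\zeta=0$.

Suppose first that $W_0$ fails to be in general position with some $V_j$. By (FT), one of the $G_j$ has a derivative $\partial_\zeta^\alpha G_j(0)\neq0$. Take $d(W_0)=|\alpha|$. For small $\delta(W_0)$ and large $R$, the hypothesis of Lemma \ref{split} then forces $u_j=0$, and there is nothing to prove.

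Suppose instead that $W_0$ is in general position with every $V_j$. For each $j$ there is then either no equation $G$ or no variable $\zeta$, so \eqref{bautin} is trivial. We need only check that the two lower-dimensional systems inherit (FT).

The $j$th zero set of the first system is $W_0$ if $V_j\cap W_0=\{0\}$, and is otherwise the diffeomorphic projection of $S_j$ into $W_0$. That of the second is the origin if $V_j+W_0=\R^n$, and is otherwise the transverse slice $S_j\cap W_0^\perp$. A critical subspace $W'$ for either system gives a critical subspace $W$ for the original datum, namely $W'$ or $W_0\oplus W'$ respectively.

If all the new zero sets are degenerate along $W'$, then all the $S_j$ are degenerate along $W$. For the trivial zero sets this is because $W$ and $V_j$ are in general position. For a slice we use the same submanifold, and for a projection we lift the submanifold to $\{t=0\}$. By (FT), $W$ is in general position with every $V_j$, and this property passes to $W'$. The claim follows.

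It remains to see that (FT) is generic. Fix $V_j$ and a subspace $W_0$ that is not in general position with it, so that both $G$ and $\zeta$ are present. Adding a homogeneous polynomial of degree $l\geq2$ in $\zeta$ to one of the last $a_j$ equations adds the same polynomial to the corresponding component of $G$. So the vanishing of $G(0,\zeta,0)$ to order $n^2+2$ imposes at least $n^2+1$ independent conditions on the $(n^2+2)$-jet of $S_j$. The subspace $W_0$ depends on fewer than $n^2$ parameters. Hence the jets for which these conditions hold for some such $W_0$ form a semialgebraic set of positive codimension. If the jet of every $S_j$ lies outside the closure of the corresponding set, then (FT) holds. This completes the proof of Theorem \ref{smooth}.

\end{document}
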